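\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\gfrak}{\mathfrak g}
\newcommand{\rfrak}{\mathfrak r}
\newcommand{\Pol}{\mathcal P}
\newcommand{\Inv}{\mathcal I}
\newcommand{\mg}{\mathsf m}
\newcommand{\wt}{\mathsf w}
\newcommand{\diff}{\,\mathrm d}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}

\title[A sub-Weyl bound for Epstein zeta functions]{A sub-Weyl bound for the Epstein zeta function of an arbitrary binary form}
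\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Epstein zeta function of any real positive definite binary quadratic form is shown to be $O(|t|^{19/60+\varepsilon})$ on the critical line, lowering Titchmarsh's exponent $1/3$. The bound comes from a power saving for theta integrals along an almost unipotent orbit in a homogeneous space, which we obtain from decoupling and a Margulis function.
\end{abstract}

\maketitle

\section{Introduction}

Our main result concerns the continuation to the critical line of the Epstein zeta function $Z_Q(s)=\sum_{n\in\Z^2\setminus\{0\}}Q(n)^{-s}$.

\begin{thm}\label{thm: main}
Let $Q$ be a real positive definite binary quadratic form with $\det Q=1$. For all $\varepsilon>0$ and $|t|\geq1$,
\[
Z_Q(\tfrac12+it)\ll |t|^{\frac{19}{60}+\varepsilon}.
\]
The implied constant depends only on $\varepsilon$ and on an upper bound for $\norm{Q}$.
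\end{thm}

The Eisenstein series of $\SL_2(\Z)$ is $E(z,s)=Z_Q(s)/2\zeta(2s)$, where $Q(n)=|n_1z+n_2|^2/\im z$. As $1/\zeta(1+2it)\ll|t|^{\varepsilon}$, we get a sup-norm estimate.

\begin{coro}\label{cor: Eisenstein}
For $z$ in a fixed compact subset of the upper half plane and $|t|\geq 1$, we have $E(z,\frac12+it)\ll|t|^{\frac{19}{60}+\varepsilon}$.
\end{coro}

Convexity gives the exponent $1/2$ in these statements. The Lindel\"of hypothesis for $Z_Q$, which is the analogue for $E$ of the sup-norm conjecture of Iwaniec and Sarnak~\cite{IS}, predicts the exponent $0$ and remains open. The Weyl exponent $1/3$ was reached in 1934 by Titchmarsh~\cite{Ti-Epstein}, with a two dimensional van der Corput method. Blomer~\cite{Blomer} and Nordentoft~\cite{Nordentoft} proved versions with the same exponent that are uniform in $z$, while amplification gives $3/8$, see~\cite{Young, HX}. For a general real form we know of no published exponent below $1/3$. More is known for special forms. For example, $Z_Q$ is a product of two Dirichlet series of degree one when $Q=n_1^2+n_2^2$, and the method of Bombieri and Iwaniec~\cite{BI}, in the sharper form due to Bourgain~\cite{Bourgain}, applies to each factor. Theorem~\ref{thm: main} requires no arithmetic or Diophantine property of $Q$.

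We deduce Theorem~\ref{thm: main} from an estimate for an orbit integral in a quotient of the Jacobi group of genus two. This is the space on which quadratic exponential sums in two variables naturally live, see e.g.~\cite{MW}.

Write $e(c)=e^{2\pi ic}$. Identify $\R^2$ with $\CC$, and pair a point $x\in\CC$ with a frequency $\eta\in\CC$ by $\re(x\eta)$. This makes $\CC^2=\{(x,\eta)\}$ a real symplectic space, in which $\Z^4=\Z[i]^2$ is a self-dual lattice. Let $\gfrak$ be the space of real polynomials of degree at most $2$ on $\CC^2=\R^4$. For $h\in\gfrak$ let $h^{\rm w}$ be its Weyl quantization, and put $\exp h=e(h^{\rm w})$. These unitary operators on $L^2(\CC)$ generate a unimodular Lie group $G$ of dimension $15$, which preserves the Schwartz space and contains the scalars $\exp c=e(c)$. Its Lie algebra is $\gfrak$, with the Poisson bracket up to sign. The quotient of $G$ by the scalars is the affine symplectic group $\Sp_4(\R)\ltimes\R^4$. We use the same letter for $g\in G$ and for its affine map; then
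\begin{equation}\label{eq: Egorov}
g^{-1}\exp(h)\,g=\exp(h\circ g).
\end{equation}
For instance, the operators taking $f(x)$ to
\[
f(x-a),\qquad e\bigl(\re(bx+\tfrac12cx^2)\bigr)f(x),\qquad (d_wf)(x)=|w|^{-1}f(x/w)
\]
belong to $G$, and send $(x,\eta)$ to $(x+a,\eta)$, $(x,\eta+b+cx)$ and $(wx,\eta/w)$, respectively. See~\cite[Ch.~2 and~4]{Folland} for these facts.

Let $\Theta(f)=\sum_{n\in\Z^2}f(n)$, and let $\Gamma$ be the group of $\gamma\in G$ which lie over $\Sp_4(\Z)\ltimes\Z^4$ and satisfy $\Theta\circ\gamma=\Theta$. It maps injectively onto a subgroup of finite index in $\Sp_4(\Z)\ltimes\Z^4$, by the transformation law of theta functions~\cite[Ch.~II, \S5]{Mumford}. Hence $X=\Gamma\backslash G$ has finite volume. A Schwartz function $f$ defines the smooth, in general unbounded, function $\theta_f(\Gamma g)=\Theta(gf)$ on $X$.

Let $\ell$ be large, $T=\ell^3$ and $1\leq M\leq T$. Define $g_M\in G$ by
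\[
(g_Mf)(v)=\tfrac{\ell}{M}\,e\bigl(\re(\ell^2x-\tfrac12\ell x^2)\bigr)f(x),\qquad\text{where } v=M(1+x/\ell).
\]
Write $Q(n)=|S n|^2$ with $S\in\SL_2(\R)$, and let $g_Qf=f\circ S$. Our base point and our flow are
\[
y_0=\Gamma g_Qg_M\qquad\text{and}\qquad u_r=g_M^{-1}d_{e^{r/\ell}}\,g_M\quad(r\in\CC).
\]
Finally, let $\wt=\ell^{-2}\,1_{B_1}*1_{B_2}$, where $B_1,B_2\subset\CC$ are the rectangles
\[
B_1=[-2\ell,2\ell]\times[0,2\pi\ell),\qquad B_2=[0,\ell]\times[0,\ell].
\]

\begin{thm}\label{thm: orbit}
For every Schwartz function $f$, every unitary character $\chi$ of $\CC$ and every $\varepsilon>0$,
\[
\int_\CC\wt(r)\chi(r)\,\theta_f(y_0u_r)\diff r\ll \ell^{\,2-\frac1{20}+\varepsilon}+\ell^{1+\varepsilon}\Bigl(\frac{T}{M^2}+\frac{M^2}{T}\Bigr).
\]
The implied constant depends only on $\varepsilon$ and on upper bounds for $\norm Q$ and for finitely many Schwartz seminorms of $f$.
\end{thm}

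A small displacement transverse to the orbit changes the phase of the integrand by a quartic polynomial in $r$. The decoupling theorem of Guo and Zhang~\cite{GZ} therefore bounds the $40$th moment over $X$ of orbit integrals. We return to $y_0$ by sliding the base point along its orbit, as one shifts the variable of summation in Vinogradov's method, cf.~\cite{HB}. This step uses only the discreteness of $\Gamma$. We never need to know whether the orbit equidistributes, which is why the result is uniform in $Q$.

Decoupling was first applied to $\zeta(\frac12+it)$ in~\cite{Bourgain}. Estimates for moment curves were used to follow the transverse behavior of unipotent orbits, through one short range of scales at a time, by Lindenstrauss, Mohammadi, Wang and Yang~\cite{LMW, LMWY}; the input in~\cite{LMWY} is a projection theorem proved by decoupling~\cite{GGW}. Iterating a decoupling inequality for a model surface is a device of Pramanik and Seeger~\cite{PS}. For the cusp we use the system of inequalities of Eskin, Margulis and Mozes~\cite{EMM}, with a nearly optimal rate of contraction as in~\cite{KKLM}.

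\section{The proof, step by step}\label{sec: proof}

We prove Theorem~\ref{thm: orbit} first, and deduce Theorem~\ref{thm: main} in the last step. Fix an integer $J\geq10$ and put
\[
K=\ell^{1/J},\qquad L_j=K^j\quad(0\leq j\leq J).
\]
We may assume $K\geq2$. Implied constants may depend on $J$, $\varepsilon$, $\norm Q$, seminorms of $f$, the number of derivatives taken, and the implied constants in the hypotheses. The exponent in $K^{O(1)}$ is always absolute, so this factor is at most $\ell^\varepsilon$ once $J$ is large. The Euclidean norm of the coefficients of a polynomial $P$ is denoted by $|P|$.

\subsection*{The decoupling theorem of~\cite{GZ}}
Let $\Pol$ be the $14$ dimensional space of real polynomials on $\CC=\R^2$ of degree at most $4$ with no constant term. For $\beta\in\CC$ define $A_\beta:\Pol\to\Pol$ by
\[
(A_\beta P)(x)=P(\beta+x/K)-P(\beta).
\]
Then $\det A_\beta=K^{-40}$, and for $|\beta|\ll1$ we have
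\begin{equation}\label{eq: A beta}
K^{-4}|P|\ll|A_\beta P|\ll K^{-1}|P|.
\end{equation}

\begin{thm}[\cite{GZ, GZK}]\label{thm: decoupling}
Let $K\geq1$ be arbitrary, and let $\beta$ run over a $K^{-1}$-separated set with $|\beta|\ll1$. Suppose that each $\Psi_\beta\in L^{40}(\Pol)$ has Fourier transform supported in the unit ball. Then for every $\varepsilon>0$
\[
\int_\Pol\Bigl|\sum_\beta e(P(\beta))\Psi_\beta(A_\beta P)\Bigr|^{40}\diff P\ll K^{38+\varepsilon}\sum_\beta\int_\Pol|\Psi_\beta(A_\beta P)|^{40}\diff P.
\]
\end{thm}

This is $\ell^pL^p$ decoupling for the Parsell--Vinogradov surface $\Phi(x)=(x^a)_{1\leq|a|\leq4}$, $x\in\R^2$, at its critical exponent $p=40$. Indeed, the $\beta$th summand has Fourier support in the box
\[
\Bigl\{\Phi(\beta)+\sum_{1\leq|a|\leq4}c_a\,\partial^a\Phi(\beta)/a!\;:\;|c_a|\leq K^{-|a|}\Bigr\},
\]
and $K^{38}=(K^2)^{p/2-1}$. The formulation with such boxes is that of~\cite{GZK}.

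Displacements in $X$ will produce only the polynomials in the $12$ dimensional subspace $\Pol_0\subset\Pol$ spanned by the monomials of degree at most $3$ together with $\re x^4$, $\im x^4$ and $|x|^4$. This subspace is preserved by $A_\beta$, which has determinant $K^{-32}$ on it. For a smooth function $\Psi$ on $\Pol_0$, let $|\Psi|_N$ be the pointwise maximum of the absolute values of its partial derivatives of order at most $N$.

\begin{lemma}\label{lem: slice}
For every $0<\varepsilon<1$ there is $N$ with the following property. If $\beta$ runs over a set as in Theorem~\ref{thm: decoupling} and $\Psi_\beta\in C_c^\infty(\Pol_0)$, then
\[
\int_{\Pol_0}\Bigl|\sum_\beta e(P(\beta))\Psi_\beta(A_\beta P)\Bigr|^{40}\diff P\ll K^{46+\varepsilon}\sum_\beta\int_{\Pol_0}|\Psi_\beta|_N(A_\beta P)^{40}\diff P.
\]
\end{lemma}

\begin{proof}
Let $\lambda=K^{\varepsilon/100}$. A smooth frequency cutoff gives $\Psi_\beta=\Psi'_\beta+\Psi''_\beta$, where $\Psi'_\beta$ has Fourier support in the ball of radius $\lambda/2$ and
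\[
\norm{\Psi_\beta'}_{40}\ll\norm{\Psi_\beta}_{40},\qquad\norm{\Psi''_\beta}_{40}\ll\lambda^{-N}\bigl\lVert|\Psi_\beta|_N\bigr\rVert_{40}.
\]
There are $O(K^2)$ values of $\beta$. For $N\geq200/\varepsilon$, the triangle inequality thus disposes of the $\Psi_\beta''$.

Fix a Schwartz function $\vartheta$ on $\Pol_0^\perp$ with $\vartheta(0)=1$ and Fourier support in the ball of radius $1/2$. Extend $\Psi'_\beta$ to $\Pol$ as $\tilde\Psi_\beta=\Psi'_\beta\otimes\vartheta$. Comparing the determinants of $A_\beta$ on $\Pol$ and on $\Pol_0$, we find
\[
\int_\Pol|\tilde\Psi_\beta(A_\beta P)|^{40}\diff P\ll K^8\int_{\Pol_0}|\Psi_\beta(A_\beta P)|^{40}\diff P.
\]
By~\eqref{eq: A beta}, the function $\sum_\beta e(P(\beta))\tilde\Psi_\beta(A_\beta P)$ has Fourier support in a ball of bounded radius. It is therefore reproduced by convolution with a fixed Schwartz function, and its norm in $L^{40}(\Pol_0)$ is $\ll$ its norm in $L^{40}(\Pol)$.

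To estimate the latter, split the set of $\beta$ into $O(\lambda^2)$ subsets which are $\lambda/K$-separated. The map $A_\beta$ is the corresponding map for the parameter $K/\lambda$ followed by $P(x)\mapsto P(x/\lambda)$, and this last map has norm $1/\lambda$. So Theorem~\ref{thm: decoupling} applies to each subset with $K/\lambda$ in place of $K$. The total factor is $\ll\lambda^{78}K^{38+\varepsilon/10}K^8\leq K^{46+\varepsilon}$.
\end{proof}

\subsection*{Norms adapted to a scale}
The affine map of $g_M$ is
\begin{equation}\label{eq: gM}
(v,\mu)=g_M(x,\eta)=\Bigl(M\bigl(1+\tfrac x\ell\bigr),\ \tfrac TM\bigl(1-\tfrac x\ell+\tfrac\eta{\ell^2}\bigr)\Bigr).
\end{equation}
It follows that, with $w=e^{r/\ell}$,
\begin{equation}\label{eq: ur}
u_r(x,\eta)=\bigl(wx+\ell(w-1),\ w^{-1}\eta+\ell(w-w^{-1})x+\ell^2(w+w^{-1}-2)\bigr),
\end{equation}
and that $u_r$ preserves the complex polynomial
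\[
\Inv(x,\eta)=\eta-x^2+x\eta/\ell=(v\mu-T)/\ell.
\]
Put $\delta_L(x,\eta)=(Lx,L^2\eta)$ and $n_\beta(x,\eta)=(x+\beta,\eta+2\beta x+\beta^2)$. The unipotent maps $n_\beta$ preserve the parabola $\eta=x^2$. For $1\leq L\leq\ell$ and $|r|\ll L$, formula~\eqref{eq: ur} gives, coefficient by coefficient,
\begin{equation}\label{eq: rescale}
\delta_L^{-1}u_r\delta_L=n_{r/L}+O(L/\ell).
\end{equation}
We also have
\begin{equation}\label{eq: I rescaled}
\Inv\circ\delta_L=L^2\bigl(\eta-x^2+(L/\ell)x\eta\bigr).
\end{equation}

For $1\leq L\leq\ell$ define a norm on $\gfrak$ by
\[
\norm h_L=\inf\bigl\{|c|+|h'\circ\delta_L|\;:\;h=\re(c\Inv)+h',\ c\in\CC,\ h'\in\gfrak\bigr\}.
\]
It is nondecreasing in $L$. Moreover $|h|\ll\norm h_L$ and $|h\circ\delta_L|\ll L^2\norm h_L$.

Write $x=x_1+ix_2$ and $\eta=\eta_1+i\eta_2$, and let $\rfrak\subset\gfrak$ be spanned by the twelve monomials
\[
x_i,\qquad x_ix_j,\qquad x_i\eta_j,\qquad\eta_i\eta_j.
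\]
Restriction to the parabola, $h\mapsto h(x,x^2)$, is an isomorphism $\rfrak\to\Pol_0$. By~\eqref{eq: I rescaled}, the norm $\norm\cdot_L$ is comparable to the Euclidean norm in the basis
\begin{equation}\label{eq: basis}
1,\quad\re\Inv,\quad\im\Inv,\quad m\circ\delta_L^{-1}\quad(m\text{ one of the twelve monomials}).
\end{equation}
In particular, its unit ball has volume $\asymp L^{-(2\cdot1+3\cdot2+4\cdot3+3\cdot4)}=L^{-32}$.

For $F\in C^\infty(X)$ let $R_gF(y)=F(yg)$ and $\partial_hF(y)=\frac{\mathrm d}{\mathrm d\tau}F(y\exp\tau h)|_{\tau=0}$. Define
\[
|F|_{L,N}(y)=\sup\bigl\{|\partial_{h_1}\cdots\partial_{h_j}F(y)|:0\leq j\leq N,\ \norm{h_i}_L\leq1\bigr\},
\]
and let $\norm F_{L,N}$ be the norm of $|F|_{L,N}$ in $L^{40}(X)$. Both are nonincreasing in $L$. Up to a constant factor, one may take the $h_i$ from the basis~\eqref{eq: basis}. We call $F$ \emph{genuine} if $F(y\exp c)=e(c)F(y)$ for all $c\in\R$. Each $\theta_f$ is genuine, and $R_g$ and $\partial_h$ preserve this property.

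\begin{lemma}\label{lem: norms}
Let $1\leq L\leq\ell$.
\begin{enumerate}
\item If $|r|\ll L$, then $\norm{h\circ u_r}_L\ll\norm h_L$ and $|R_{u_r}F|_{L,N}(y)\ll|F|_{L,N}(yu_r)$.
\item Consider the function $h\mapsto F(y\exp h)$ on $\gfrak$. At a point with $\norm h_L\ll L$, its derivatives of order at most $N$ in directions $k$ with $\norm k_L\ll1$ are $\ll|F|_{L,N}(y\exp h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim in (1) follows from~\eqref{eq: rescale} and $\Inv\circ u_r=\Inv$. It implies the second, because $\partial_hR_g=R_g\partial_{h\circ g}$ by~\eqref{eq: Egorov}.

For (2), note that $[h,k]\circ\delta_L=L^{-3}[h\circ\delta_L,k\circ\delta_L]$, and that $[\re\Inv,\im\Inv]=0$ since $\Inv$ is holomorphic. With~\eqref{eq: I rescaled} this gives
\[
\norm{[h,k]}_L\ll L^{-1}\norm h_L\norm k_L.
\]
The derivative of $F(y\exp h)$ in the direction $k$ is $(\partial_{\mathcal J(h)k}F)(y\exp h)$, where $\mathcal J(h)=\sum_{n\geq0}(-\ad h)^n/(n+1)!$. In the basis~\eqref{eq: basis}, the entries of $\mathcal J(h)$ and all their derivatives are bounded on the set $\norm h_L\ll L$. Induction on the order completes the proof.
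\end{proof}

\subsection*{Increasing the scale}
The next proposition passes from orbit pieces of size $L$ to pieces of size $KL$. The triangle inequality would give $K^2$ in place of $K^{6/5+\varepsilon}$.

\begin{prop}\label{prop: one step}
For every $0<\varepsilon<1$ there is $N_0$ with the following property. Let $K^4\leq L\leq\ell K^{-5}$, let $b$ run over an $L$-separated subset of $\CC$ with $|b|\ll KL$, and let the $F_b\in C^\infty(X)$ be genuine. Then for all $N\geq0$
\[
\Bigl\lVert\sum_bR_{u_b}F_b\Bigr\rVert_{KL,N}\ll K^{\frac65+\varepsilon}\max_b\norm{F_b}_{L,N+N_0}.
\]
\end{prop}

\begin{proof}
Put $F=\sum_bR_{u_b}F_b$. If $h$ belongs to the basis~\eqref{eq: basis} for the scale $KL$, then $\partial_hF=\sum_bR_{u_b}\partial_{h\circ u_b}F_b$ and $\norm{h\circ u_b}_L\leq\norm{h\circ u_b}_{KL}\ll1$. So it suffices to treat $N=0$.

For $P\in\Pol_0$, let $\hat P\in\rfrak$ be the element with $\hat P(x,x^2)=P(x)$. With $\beta=b/KL$, put
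\[
h_P=\hat P\circ\delta_{KL}^{-1},\qquad k_b(P)=h_P\circ u_b-P(\beta).
\]
Both depend linearly on $P$. We claim that
\begin{equation}\label{eq: key}
\norm{k_b(P)}_L\ll|A_\beta P|.
\end{equation}
Indeed, \eqref{eq: rescale} at the scale $KL$ gives
\[
k_b(P)\circ\delta_L=q+O\bigl(|P|KL/\ell\bigr),\qquad\text{where }q=\hat P\circ n_\beta\circ\delta_{1/K}-P(\beta).
\]
We have $q(x,x^2)=(A_\beta P)(x)$; in particular $q$ has no constant term. Removing the terms $\eta_1$ and $\eta_2$, we write
\[
q=q'+\re\bigl(c(\eta-x^2)\bigr),\qquad q'\in\rfrak,\quad|c|\ll|P|.
\]
Then $q'(x,x^2)=(A_\beta P)(x)$, so $|q'|\ll|A_\beta P|$. By~\eqref{eq: I rescaled}, the second term equals $\re(cL^{-2}\Inv)\circ\delta_L+O(|P|L/\ell)$. Therefore
\[
\norm{k_b(P)}_L\ll|A_\beta P|+|P|\bigl(L^{-2}+KL/\ell\bigr)\ll|A_\beta P|+K^{-4}|P|,
\]
and~\eqref{eq: key} follows from~\eqref{eq: A beta}.

Fix a nonzero smooth function $\phi$ supported in the unit ball of $\Pol_0$, and let $y\in X$. Since $F_b$ is genuine, \eqref{eq: Egorov} shows that
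\[
\phi(K^{-4}P)\,F(y\exp h_P)=\sum_b e(P(\beta))\,\Psi_\beta(A_\beta P),
\]
where $\Psi_\beta$ is defined by
\[
\Psi_\beta(A_\beta P)=\phi(K^{-4}P)\,F_b\bigl(yu_b\exp k_b(P)\bigr).
\]
As a function of $A_\beta P$, the first factor has bounded derivatives, by~\eqref{eq: A beta}. On its support $\norm{k_b(P)}_L\ll K^3\leq L$. Hence~\eqref{eq: key} and Lemma~\ref{lem: norms}(2) give
\[
|\Psi_\beta|_{N_0}(A_\beta P)\ll1_{|P|\leq K^4}\,|F_b|_{L,N_0}\bigl(y\exp(h_P)u_b\bigr).
\]
Now apply Lemma~\ref{lem: slice}, which determines $N_0$, and integrate over $y\in X$. The measure on $X$ is right invariant, so the integral in $P$ contributes a factor comparable to the volume of $\{|P|\leq K^4\}$ to each side. Cancelling it, we get
\[
\int_X|F|^{40}\ll K^{46+\varepsilon}\sum_b\norm{F_b}_{L,N_0}^{40}\ll K^{48+\varepsilon}\max_b\norm{F_b}_{L,N_0}^{40}.\qedhere
\]
\end{proof}

\begin{coro}\label{cor: many steps}
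There is $N=N(J)$ with the following property. Let $0\leq j\leq J$, let $b$ run over an $L_j$-separated set with $|b|\ll\ell$, and let the $F_b\in C^\infty(X)$ be genuine. Then
\[
\Bigl\lVert\sum_bR_{u_b}F_b\Bigr\rVert_{\ell,1}\ll K^{O(1)}(\ell/L_j)^{6/5}\max_b\norm{F_b}_{L_j,N}.
\]
\end{coro}

\begin{proof}
If $j<J$, tile $\CC$ by squares of side $L_{j+1}$. Since $r\mapsto u_r$ is a homomorphism, the sum equals $\sum_{b'}R_{u_{b'}}F_{b'}'$. Here $b'$ runs over the centers of the squares, and $F'_{b'}$ is the sum of $R_{u_{b-b'}}F_b$ over the $b$ in the square of $b'$. We repeat this regrouping up to the scale $L_J=\ell$. There $O(1)$ terms remain, and Lemma~\ref{lem: norms}(1) applies to each.

For the passage from $L_i$ to $L_{i+1}$ with $4\leq i\leq J-5$, use Proposition~\ref{prop: one step} with $\varepsilon=1/J$. For the at most eight other values of $i$, the triangle inequality and Lemma~\ref{lem: norms}(1) cost $O(K^2)$ each.
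\end{proof}

\subsection*{From mean values to a single orbit}
A Sobolev inequality at one point would lose the factor $\ell^{32}$. Averaging along the orbit of $y_0$ reduces the loss to $\ell^{30}$, and this is the source of our saving.

\begin{prop}\label{prop: slide}
For every $F\in C^\infty(X)$,
\[
\ell^{-2}\int_{B_1}|F(y_0u_r)|^{40}\diff r\ll\ell^{30}\norm F_{\ell,1}^{40}.
\]
\end{prop}

\begin{proof}
Let $\Omega=\{\exp h:\norm h_\ell\leq c_0\}$, where $c_0>0$ is a small absolute constant. Since $|h|\ll\norm h_\ell$, the exponential map is injective on this ball and has Jacobian $\asymp1$ there. Apply the Sobolev embedding $W^{1,40}\subset L^\infty$, valid in dimension $15$, in the coordinates~\eqref{eq: basis}. With Lemma~\ref{lem: norms}(2) it gives
\[
|F(y)|^{40}\ll\ell^{32}\int_\Omega|F|_{\ell,1}(yg)^{40}\diff g\qquad(y\in X).
\]
Write the integral over $B_1$ as an average of sums over cosets of $\Z[i]$. It then suffices to show that, when $r$ is restricted to the points of one coset in $B_1$ and $g$ to $\Omega$, the map $(r,g)\mapsto y_0u_rg$ has fibers of size $O(1)$.

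If $(r,g)$ and $(r',g')$ lie in the same fiber, then
\[
\gamma=g_Q\,d_{e^{r'/\ell}}\,\bigl(g_Mg'g^{-1}g_M^{-1}\bigr)\,d_{e^{-r/\ell}}\,g_Q^{-1}\in\Gamma.
\]
In the coordinates~\eqref{eq: gM} we have
\[
x/\ell=v/M-1,\qquad\eta/\ell^2=\mu M/T+v/M-2,\qquad\Inv=(v\mu-T)/\ell.
\]
As $1\leq M\leq T$, all nonconstant coefficients of $h\circ g_M^{-1}$ are $O(1)$ when $\norm h_\ell\leq c_0$. By~\eqref{eq: Egorov}, the affine maps in $g_M\Omega g_M^{-1}$ thus form a bounded set. The affine maps of $g_Q$ and of the two dilations are bounded as well. So there are $O(1)$ possibilities for $\gamma$.

If $(r',g')$ and $(r'',g'')$ give the same $\gamma$, then $u_{r'-r''}=g''g'^{-1}$ is bounded. By~\eqref{eq: ur} this forces $r'-r''\in2\pi i\ell\Z+O(1)$. Hence each $\gamma$ arises from $O(1)$ values of $r'$, and $r'$ determines $g'$.
\end{proof}

Given $F\in C^\infty(X)$, put $F^\sharp=\int_{B_2}\chi(r)R_{u_r}F\diff r$. The definition of $\wt$, H\"older's inequality and Proposition~\ref{prop: slide} give
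\begin{equation}\label{eq: sharp}
\int_\CC\wt(r)\chi(r)F(y_0u_r)\diff r=\ell^{-2}\int_{B_1}\chi(r)F^\sharp(y_0u_r)\diff r\ll\ell^{3/4}\norm{F^\sharp}_{\ell,1}.
\end{equation}
Note that $\frac34+\frac65=2-\frac1{20}$. If $\theta_f$ and its derivatives were bounded, Theorem~\ref{thm: orbit} would now follow from Corollary~\ref{cor: many steps} with $j=0$.

\subsection*{Excursions to the cusp}
Where $\theta_f$ is large, we will start the iteration at a larger scale. The scale is chosen with a Margulis function.

Let $\dot g$ be the linear part of the affine map of $g$. To $y=\Gamma g$ and $L\geq1$ attach the lattice
\[
\Delta_L(y)=L^{3/2}\delta_L^{-1}\dot g^{-1}\Z^4,
\]
which is self-dual for the symplectic form. For $g'\in G$ we have
\begin{equation}\label{eq: Delta}
\Delta_L(yg')=\bigl(\delta_L^{-1}\dot g'^{-1}\delta_L\bigr)\Delta_L(y).
\end{equation}
For a self-dual lattice $\Delta$, let $\alpha_i(\Delta)$ be the maximum of $\cov(\Sigma)^{-1}$ over the subgroups $\Sigma\subset\Delta$ of rank $i$, where $\cov(\Sigma)$ is the covolume of $\Sigma$ in its span. Then $\alpha_0=\alpha_4=1$. Self-duality gives $\alpha_3=\alpha_1$, and Minkowski's theorem gives $\alpha_1\gg1$. Put
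\[
\mg=K^{-5}\alpha_1^2+\alpha_2,\qquad\mg_j(y)=\mg\bigl(\Delta_{L_j}(y)\bigr).
\]
By~\eqref{eq: rescale} and~\eqref{eq: Delta},
\begin{equation}\label{eq: stable}
\mg_j(yu_r)\asymp\mg_j(y)\qquad\text{for }|r|\ll L_j.
\end{equation}

\begin{lemma}\label{lem: theta}
For all $N$ and $y\in X$, we have $|\theta_f|_{1,N}(y)\ll K^5\mg_0(y)$.
\end{lemma}

\begin{proof}
Since $\partial_h\theta_f=2\pi i\,\theta_{h^{\rm w}f}$, we may take $N=0$. For $a\in\CC^2$ let $\pi(a)\in G$ lie over the translation by $a$. Poisson summation in $n$, applied to $|\Theta(\varphi)|^2=\sum_k\sum_n\varphi(n+k)\overline{\varphi(n)}$, gives $|\Theta(\varphi)|^2\leq\sum_{a\in\Z^4}|\langle\pi(a)\varphi,\varphi\rangle|$. Take $\varphi=gf$, where $y=\Gamma g$. The function $|\langle\pi(a)f,f\rangle|$ decays rapidly in $a$, so
\[
|\theta_f(y)|^2\leq\sum_{a\in\Delta_1(y)}|\langle\pi(a)f,f\rangle|\ll\#\{a\in\Delta_1(y):|a|\leq1\}\ll\max_i\alpha_i(\Delta_1(y)).
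\]
The last step is Minkowski's second theorem. The maximum is at least $1$, and it is $\ll K^5\mg_0(y)$.
\end{proof}

\begin{lemma}\label{lem: Margulis}
For $0\leq j<J$ and $y\in X$,
\[
L_{j+1}^{-2}\int_{|r|\leq2L_{j+1}}\mg_j(yu_r)\diff r\ll\frac{\log K}K\,\mg_{j+1}(y)+K^{10}.
\]
\end{lemma}

\begin{proof}
Let $\Delta=\Delta_{L_{j+1}}(y)$, and put
\[
b_z(x,\eta)=\bigl(K^{-1/2}x,\ K^{1/2}(\eta+zx)\bigr).
\]
By~\eqref{eq: ur} and~\eqref{eq: Delta}, the lattice $\Delta_{L_j}(yu_r)$ is the image of $b_z\Delta$ under $(x,\eta)\mapsto(w^{-1}x,w\eta)$, where $w=e^{r/\ell}$ and $z=\ell(w^{-2}-1)/L_{j+1}$. In our range $|w|\asymp1$ and $|\mathrm dz/\mathrm dr|\asymp1/L_{j+1}$, and $r\mapsto z$ is an $O(1)$-to-one map into a fixed disc $D$ centered at $0$. It is therefore enough to bound $\int_D\mg(b_z\Delta)\diff z$. For $z\in D$, the maps $b_z^{\pm1}$ change the covolume of any discrete subgroup by a factor of at most $\kappa$, for some $\kappa\asymp K$.

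We first show that, for subgroups $\Sigma_1$ and $\Sigma_2$ of ranks $1$ and $2$,
\begin{equation}\label{eq: contraction}
\int_D\frac{\cov(\Sigma_1)^2}{\cov(b_z\Sigma_1)^2}\diff z\ll\frac{\log K}K,\qquad\int_D\frac{\cov(\Sigma_2)}{\cov(b_z\Sigma_2)}\diff z\ll\frac{\log K}K.
\end{equation}
Let $(x,\eta)$ be a unit vector in the span of $\Sigma_1$. If $|x|$ is below a small constant, the first integrand is $\ll1/K$. Otherwise it is $\ll(K^{-1}+K|z+\eta/x|^2)^{-1}$. In both cases the first bound follows.

Next let $(x,\eta),(x',\eta')$ be an orthonormal basis of the span of $\Sigma_2$. Projection to the $\eta$-plane shows that the second integrand is $\ll\min\{K,(K|q(z)|)^{-1}\}$, where
\[
q(z)=\im\bigl(\overline{(\eta+zx)}\,(\eta'+zx')\bigr)=q_2|z|^2+\re(q_1z)+q_0.
\]
The polynomial $q$ is not identically zero. Otherwise our real plane would meet every complex line $\{\eta=-zx\}$ nontrivially, whereas the complex lines it meets form a smooth image of a circle. By compactness, $|q|\asymp1$.

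We deduce that $\{z\in D:|q(z)|\leq\tau\}$ has area $\ll\tau$ for all $\tau>0$. If $|q_2|\gg1$, this set lies in a disc or annulus of area at most $2\pi\tau/|q_2|$. If $|q_1|\gg1$ and $|q_2|$ is small in comparison, a fixed directional derivative of $q$ is $\gg1$ on $D$. If both are small, then $|q(z)|\gg1$ on $D$. Summing over dyadic $\tau\geq K^{-2}$ gives the second bound in~\eqref{eq: contraction}.

We now argue as in~\cite[\S5]{EMM}, writing $\alpha_i=\alpha_i(\Delta)$. Let $i\in\{1,2\}$, and let the primitive subgroup $\Sigma$ attain $\alpha_i$. If all other primitive subgroups of rank $i$ have covolume at least $\kappa^2/\alpha_i$, then $b_z\Sigma$ attains $\alpha_i(b_z\Delta)$ for every $z\in D$, and~\eqref{eq: contraction} applies. Otherwise some primitive $\Sigma'\neq\Sigma$ has smaller covolume than this. The inequality
\[
\cov(\Sigma\cap\Sigma')\cov(\Sigma+\Sigma')\leq\cov(\Sigma)\cov(\Sigma')
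\]
then gives $\alpha_i^2\leq\kappa^2\alpha_{i-k}\alpha_{i+k}$ for some $1\leq k\leq i$. This means $\alpha_1^2\ll K^2\alpha_2$ if $i=1$, and $\alpha_2\ll K\alpha_1$ if $i=2$. Since $\alpha_i(b_z\Delta)\leq\kappa\alpha_i$, in all cases
\begin{align*}
\int_D\alpha_1(b_z\Delta)^2\diff z&\ll\frac{\log K}K\,\alpha_1^2+K^4\alpha_2,\\
\int_D\alpha_2(b_z\Delta)\diff z&\ll\frac{\log K}K\,\alpha_2+K^2\alpha_1.
\end{align*}
Multiply the first line by $K^{-5}$, add the second, and use $K^2\alpha_1\leq K^{-6}\alpha_1^2+K^{10}$.
\end{proof}

Let $E_j$ be the set of points which are high in the cusp at all scales below $L_j$:
\[
E_j=\bigl\{y\in X:\mg_i(y)\geq\tfrac12K^{11}\text{ for all }0\leq i<j\bigr\}.
\]

\begin{lemma}\label{lem: excursion}
For $0\leq j\leq J$ and $y\in X$,
\[
\int_{|r|\leq L_j}(1_{E_j}\mg_0)(yu_r)\diff r\ll(\log K)^jL_j\bigl(\mg_j(y)+K^{11}\bigr).
\]
\end{lemma}

\begin{proof}
For $j=0$ this follows from~\eqref{eq: stable}. Assume it for some $j<J$, and put
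\[
I(y)=\int_{|r|\leq L_j}(1_{E_{j+1}}\mg_0)(yu_r)\diff r.
\]
If $I(y)\neq0$, then $\mg_j(y)\gg K^{11}$ by~\eqref{eq: stable}. As $E_{j+1}\subset E_j$, we get $I(y)\ll(\log K)^jL_j\mg_j(y)$ for every $y$. By Fubini's theorem and Lemma~\ref{lem: Margulis}, the integral for $j+1$ is
\[
\ll L_j^{-2}\int_{|r|\leq2L_{j+1}}I(yu_r)\diff r\ll(\log K)^jL_jK^2\Bigl(\frac{\log K}K\,\mg_{j+1}(y)+K^{10}\Bigr),
\]
as required.
\end{proof}

\subsection*{Choosing the initial scale}
We can now prove Theorem~\ref{thm: orbit}. On the space of self-dual lattices, convolve the indicator of $\{\mg\leq K^{11}\}$ with a fixed smooth probability density supported near the identity of $\Sp_4(\R)$. This gives a function $0\leq\psi\leq1$ whose Lie derivatives of each order are bounded independently of $K$. It equals $1$ where $\mg\leq\frac12K^{11}$, and $0$ where $\mg\geq2K^{11}$. Put $\psi_j(y)=\psi(\Delta_{L_j}(y))$ and
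\[
\rho_j=\psi_j\prod_{i<j}(1-\psi_i)\quad(0\leq j\leq J),\qquad\rho_\infty=\prod_{i\leq J}(1-\psi_i).
\]
These functions are invariant under scalars, and their sum is $1$.

By~\eqref{eq: Delta}, the flow $\exp\tau h$ moves $\Delta_L(y)$ by a linear flow whose generator has norm $\ll L^{-3}|h\circ\delta_L|\ll\norm h_L$. So $|\psi_i|_{L_j,N}\leq|\psi_i|_{L_i,N}\ll1$ for $i\leq j$. Fix $0\leq j\leq J$. By Lemma~\ref{lem: theta}, the genuine function $F=\rho_j\theta_f$ satisfies
\begin{equation}\label{eq: F}
|F|_{L_j,N}\ll K^5\,\mg_0\,1_{E_j}\,1_{\{\mg_j\leq2K^{11}\}}.
\end{equation}
Write $F^\sharp=\sum_bR_{u_b}F_b$, where $b\in L_j\Z[i]$, $|b|\ll\ell$, and
\[
F_b=\int_{[-L_j/2,\,L_j/2)^2}(1_{B_2}\chi)(b+r)\,R_{u_r}F\diff r.
\]
Lemma~\ref{lem: norms}(1) gives $|F_b|_{L_j,N}(y)\ll\int_{|r|\leq L_j}|F|_{L_j,N}(yu_r)\diff r$. By~\eqref{eq: F} and~\eqref{eq: stable}, this vanishes unless $\mg_j(y)\ll K^{11}$. In that case it is $\ll K^{O(1)}L_j$, by Lemma~\ref{lem: excursion} and $(\log K)^J\ll K$. Since $X$ has finite volume,
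\[
\norm{F_b}_{L_j,N}\ll K^{O(1)}L_j\leq K^{O(1)}L_j^{6/5}.
\]
Corollary~\ref{cor: many steps} now gives $\norm{F^\sharp}_{\ell,1}\ll K^{O(1)}\ell^{6/5}$. By~\eqref{eq: sharp}, each $\rho_j\theta_f$ with $j\leq J$ contributes $\ll K^{O(1)}\ell^{2-1/20}$ to the integral in Theorem~\ref{thm: orbit}.

The function $\rho_\infty$ is supported in $E_J$, and we estimate its contribution in absolute value. Cover the support of $\wt$ by $O(1)$ discs of radius $\ell$. Lemmas~\ref{lem: theta} and~\ref{lem: excursion}, together with~\eqref{eq: stable}, give
\[
\int_\CC\wt(r)\,|\rho_\infty\theta_f|(y_0u_r)\diff r\ll K^{O(1)}\ell\,\bigl(\mg_J(y_0)+1\bigr).
\]
By~\eqref{eq: gM}, the lattice $\Delta_\ell(y_0)$ is the image of $\Z^4$ under the map $(x,\eta)\mapsto(T^{1/2}M^{-1}x,\,T^{-1/2}M\eta)$, composed on each side with a bounded map of determinant one. Hence $\mg_J(y_0)\ll T/M^2+M^2/T$. Taking $J$ large in terms of $\varepsilon$ proves Theorem~\ref{thm: orbit}.\qed

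\subsection*{From the orbit integral to the zeta function}
It remains to deduce Theorem~\ref{thm: main}. Let $\Lambda=S\Z^2\subset\CC$, so that $Z_Q(s)=\sum_{0\neq v\in\Lambda}|v|^{-2s}$. We may assume that $t$ is negative and $|t|$ is large. Put $T=|t|/\pi$ and $\ell=T^{1/3}$.

The function $\pi^{-s}\Gamma(s)Z_Q(s)$ is invariant under $s\mapsto1-s$, and its only poles are simple poles at $0$ and $1$. The usual contour shift gives the approximate functional equation, see~\cite[Thm.~5.3 and Prop.~5.4]{IK}; the proofs there use no Euler product. It implies
\[
|Z_Q(\tfrac12+it)|\leq2\Bigl|\sum_{0\neq v\in\Lambda}|v|^{-1-2it}\,V_t(|v|^2)\Bigr|+O(1),
\]
where $y^kV_t^{(k)}(y)\ll_{k,A}(1+y/|t|)^{-A}$ for all $k,A\geq0$. After a dyadic partition of unity, it suffices to prove that
\[
\mathcal S(M):=\sum_{v\in\Lambda}W\Bigl(\frac{|v|}M\Bigr)\frac{e(T\log|v/M|)}{|v|}\ll T^{\frac{19}{60}+\varepsilon}
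\]
for $1\leq M\leq T^{3/5}$. Here $W$ is supported in $[\frac12,2]$ and has bounded derivatives of each order. For $M\leq T^{1/4}$ the trivial bound $\mathcal S(M)\ll M$ is enough.

\medskip

Suppose that $T^{1/4}\leq M\leq T^{41/120}$. Van der Corput's fourth derivative test~\cite[Thm.~5.13]{Ti-book} states that, if $|\varphi^{(4)}|\asymp\lambda$ on an interval of length $O(M)$, then the sum of $e(\varphi(n))$ over this interval is $\ll M\lambda^{1/14}+M^{3/4}\lambda^{-1/14}$. Cut the plane into $O(1)$ sectors of angle at most $1/100$. In each sector choose a primitive vector $v_0\in\Lambda$ with $|v_0|\asymp1$. On the part of that sector where $|v|\asymp M$, the fourth derivative of $T\log|v|$ in the direction $v_0$ is $-6T\re(v_0^4/v^4)$, which has size $\asymp T/M^4$. The relevant lattice points lie on $O(M)$ segments parallel to $v_0$. On each of them the weight has supremum and variation $O(1/M)$. By partial summation,
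\[
\mathcal S(M)\ll T^{\frac1{14}}M^{\frac57}+T^{-\frac1{14}}M^{\frac{29}{28}}\ll T^{\frac{53}{168}}\leq T^{\frac{19}{60}}.
\]

\medskip

Suppose finally that $T^{41/120}\leq M\leq T^{3/5}$, so that $T/M^2+M^2/T\ll T^{19/60}=\ell^{19/20}$. Fix a smooth function $\omega$ supported in the unit disc with $\int\omega=1$, let $\Log$ be the principal logarithm, and put
\[
W_0(v)=\int_\CC\wt(r)\,\omega\bigl(\ell\Log(e^{-r/\ell}v/M)\bigr)\diff r.
\]
This function is bounded and supported where $|v|\asymp M$. Since $\sum_{k\in\Z}\wt(r+2\pi i\ell k)=1$ for $|\re r|\leq\ell$, it equals $1$ when $\frac12M\leq|v|\leq2M$. By Fourier inversion,
\[
W(|v|/M)=W_0(v)\int_\R\widetilde W(\xi)\,e\bigl(\xi\log|v/M|\bigr)\diff\xi,
\]
where $\widetilde W$ decays rapidly. The range $|\xi|>\ell$ contributes $O(1)$ to $\mathcal S(M)$.

For $|\xi|\leq\ell$, define
\[
f_\xi(x)=\frac{\omega(\ell\Log(1+x/\ell))}{|1+x/\ell|}\,e\Bigl((T+\xi)\log|1+x/\ell|-\re\bigl(\ell^2x-\tfrac12\ell x^2\bigr)\Bigr).
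\]
We have $T\Log(1+x/\ell)=\ell^2x-\frac12\ell x^2+\frac13x^3-\frac1{4\ell}x^4+\cdots$. So the $f_\xi$ are supported in a fixed disc, and their derivatives of each order are bounded uniformly in $\xi$ and $\ell$. Let $\chi(r)=e((T+\xi)\re r/\ell)$. Since $g_Mu_r=d_{e^{r/\ell}}g_M$,
\[
\chi(r)\,(g_Mu_rf_\xi)(v)=\frac\ell{|v|}\,\omega\bigl(\ell\Log(e^{-r/\ell}v/M)\bigr)\,e\bigl((T+\xi)\log|v/M|\bigr).
\]
Integrating against $\wt$ and summing over $\Lambda$, we obtain
\[
\sum_{v\in\Lambda}W_0(v)\frac{e((T+\xi)\log|v/M|)}{|v|}=\frac1\ell\int_\CC\wt(r)\chi(r)\,\theta_{f_\xi}(y_0u_r)\diff r.
\]
By Theorem~\ref{thm: orbit}, the right side is $\ll\ell^{19/20+\varepsilon}\leq T^{19/60+\varepsilon}$. Integration against $\widetilde W$ gives the same bound for $\mathcal S(M)$, and Theorem~\ref{thm: main} follows.\qed

\end{document}
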